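\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\RR}{\mathbf R}
\newcommand{\TT}{\boldsymbol\theta}
\newcommand{\ME}{\mathbb E}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\lmar}{\ell^{\mathrm{mar}}}
\newcommand{\ljoint}{\ell^{\mathrm{joint}}}
\newcommand{\lseq}{\ell^{\mathrm{seq}}}
\allowdisplaybreaks

\begin{document}

\title{Matching the Global Maximum Likelihood in Large-Scale Latent Class Analysis with Arbitrary Binary Responses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Latent class models are usually fitted by maximum likelihood, but the global maximum is hard to compute. Existing guarantees for efficient methods require the data to follow the model exactly or almost exactly, which is implausible for long tests. We remove this requirement. We give a deterministic method that predicts each subject's responses from those of the preceding subjects. For \emph{every} $N\times J$ binary matrix with $N\ge(J/\varepsilon)^{C\log(L/\varepsilon)}$, its predictive log-likelihood is at least the global maximum log-likelihood of the $L$-class model minus $\varepsilon N$. It runs in time polynomial in $N$. Consequently, for any response distribution, one can match the Kullback--Leibler error of the best $L$-class model in quasi-polynomial time, with leading constant one and additive error $\varepsilon$. With $N$ polynomial in $J$ and $L$, the loss per subject is $O(L^{c})$ for any fixed $c>0$, however many items there are. The method also certifies the near-optimality of EM solutions and gives a clustering bound under local dependence of arbitrary form. Its output is not itself a latent class model; requiring this makes the problem NP-hard already for two classes. Reducing the order of the exponent $\log L$ would give faster algorithms for sparse parity with noise.
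\end{abstract}

\section{Introduction}

A latent class model (LCM) explains the association among categorical responses by a small number of unobserved subpopulations, within each of which the responses are independent \citep{LH68,G74}. These models are standard in educational testing, psychiatry and survey research, and cognitive diagnosis models are special cases. In learning theory they are called mixtures of product distributions. We consider $N$ subjects, $J$ binary items and $L$ classes, all of which may be large.

Our starting point is the work of \citet{ZGX23}. They initialize the EM algorithm with the tensor method of \citet{AGHKT14}, and their simulations indicate that this finds the maximum likelihood estimator (MLE). They also prove clustering consistency of the joint MLE. Two questions remain.

The first question is whether an efficient method can provably reach the global maximum of the likelihood. Spectral and moment methods have guarantees under rank or separation conditions \citep{JO14,GJMRS24,LG25}. Without such conditions, \citet{FOS08} estimate the response distribution in time $(J/\varepsilon)^{O(L^3)}$. \citet{CM19} reduce the exponent of $J$ to $O(L^2)$, the best published bound we know of. Both bounds are exponential in the number of classes.

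The second question is what can be guaranteed when the model is wrong. All the results above assume that the data come from an LCM. \citet{ZGX23} examine local dependence by simulation, and \citet{LeeG26} give theory for a block-structured form of it. Robust methods for one or two product components tolerate a small perturbation in total variation \citep{DKKLMS16,ADKL25}. For a long test, however, even mild dependence between neighboring items typically puts the response distribution at total variation distance near one from the model. The MLE is still meaningful there, because it targets the closest LCM in Kullback--Leibler (KL) divergence. Bayesian averaging competes with the MLE on arbitrary data \citep[Chapter 9]{CBL06}, but requires integrating a multimodal function of $JL$ parameters.

This paper answers both questions at the level of the likelihood. We construct a sequential estimator that comes within $\varepsilon$ per subject of the global maximum log-likelihood on every response matrix with quasi-polynomially many rows (Theorem~\ref{thm:main}). There is no assumption on separation, rank, class proportions, item parameters or local independence, and the rows need not be random. To our knowledge this is the first efficient guarantee of this kind for LCMs, even for $L=2$.

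The estimator never searches for the classes. It predicts one item at a time and keeps its residuals nearly orthogonal to a family of low-degree polynomials. The main work is to show that no LCM can outperform such a predictor. A likelihood ratio against a class is close to a low-degree polynomial only for subjects whose predictions lie near the item parameters of that class. Those parameters are unknown. However, the predictions made for the \emph{first} such subject can stand in for them, and the estimator can afford to try every earlier subject in this role.

Section~\ref{sec:model} defines the likelihoods and Section~\ref{sec:est} describes the estimator. Section~\ref{sec:theory} states its guarantees, Section~\ref{sec:limits} gives computational limits, and Section~\ref{sec:disc} concludes. The proofs are in the appendices.

\section{Latent Class Models and Their Likelihoods}\label{sec:model}

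Let $\RR\in\{0,1\}^{N\times J}$ have rows $\RR_i$ and entries $R_{i,j}$. Write $[L]=\{1,\dots,L\}$ and $y_+=\max(y,0)$. For a probability $\theta\in[0,1]$ put $\theta(1)=\theta$ and $\theta(0)=1-\theta$. A vector $\TT\in[0,1]^J$ of item parameters defines the product distribution $Q_{\TT}(x)=\prod_j\theta_j(x_j)$.

\subsection{Random Effects and Fixed Effects}

Treating class memberships as random, with proportions $\mathbf p$, gives the marginal likelihood. Treating them as parameters gives the joint likelihood. The two global maxima are
\[
\lmar_L=\max_{\mathbf p,\TT_1,\dots,\TT_L}\sum_{i=1}^N\log\sum_{l=1}^Lp_lQ_{\TT_l}(\RR_i),
\qquad
\ljoint_L=\max_{\TT_1,\dots,\TT_L}\sum_{i=1}^N\max_{l\in[L]}\log Q_{\TT_l}(\RR_i).
\]
They satisfy
\begin{equation}\label{eq:sandwich}
\ljoint_L-N\log L\le\lmar_L\le\ljoint_L .
\end{equation}

\subsection{The Sequential Likelihood}

A \emph{sequential estimator} computes from $\RR_1,\dots,\RR_{i-1}$ a probability distribution $H_i$ on $\{0,1\}^J$. Its log-likelihood is
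\[
\lseq=\sum_{i=1}^N\log H_i(\RR_i).
\]
Every subject is thus scored out of sample, whereas $\lmar_L$ and $\ljoint_L$ are optimized in hindsight. We specify $H_i$ by the probability $h_{i,j}$ that it assigns to a positive response on item $j$, given the responses to the earlier items. Then $H_i(\RR_i)=\prod_jh_{i,j}(R_{i,j})$.

\section{Estimation Procedure}\label{sec:est}

The procedure has two integer parameters, a resolution $m\ge8$ and a degree $D\ge1$. Throughout we assume
\begin{equation}\label{eq:N}
N\ge(mJ)^{40D}.
\end{equation}

\subsection{Preliminaries about Item Scores}

For each item the procedure chooses a raw forecast $f\in[0,1]$ and announces the smoothed probability
\[
h=(1-1/m)f+1/(2m).
\]
Let $\ME_f$ denote expectation over $x\sim\mathrm{Bernoulli}(f)$. For $\theta$ in the grid $\Theta=\{0,1/m,\dots,1\}$ define three scores:
\begin{equation}\label{eq:scores}
t_\theta(f,x)=\sqrt{\frac{(1-1/m)\,\theta(x)}{h(x)}}-1,\qquad
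\kappa_\theta(f)=-\ME_f\,t_\theta,\qquad
\zeta_\theta(f,x)=\xi-\ME_f\,\xi .
\end{equation}
Here $\xi=\log(1+t_\theta)$ if $t_\theta\ge0$, and $\xi=t_\theta$ otherwise. Roughly, $1+t_\theta$ is the square root of a likelihood ratio, $\kappa_\theta$ is a squared Hellinger distance, and $\zeta_\theta$ is a centered log-likelihood ratio. Since $h(x)\ge1/(2m)$, all three scores are bounded by $m$ in absolute value and are $O(m^{3/2})$-Lipschitz in $f$.

We also need a distance between forecasts. The two numbers $f(x)\sqrt{(1-1/m)/h(x)}$, $x=0,1$, have sum of squares at most one, because $h(x)\ge(1-1/m)f(x)$. Append a nonnegative third coordinate to obtain a unit vector $u(f)\in\mathbb R^3$, and put
\[
\rho(f,f')=\tfrac12\|u(f)-u(f')\|^2 .
\]

\subsection{Localized Moment Tests}

Let $f_{i,j}$ be the raw forecast for subject $i$ and item $j$. A \emph{scale} is a power of two $v$ with $1\le v\le N$. For a subject $s\in[N]$ and a scale $v$, define the \emph{gate}
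\begin{equation}\label{eq:gate}
g^{s,v}_{i,j}=\mathbb I\Big\{i>s\ \text{ and }\ \sum_{k<j}\rho(f_{i,k},f_{s,k})\le4v\Big\}.
\end{equation}
The gate stays open while the forecasts for subject $i$ remain close to those made earlier for subject $s$. Once closed, it stays closed for the rest of the row.

The \emph{variables of item $k$} are the $3(m+1)$ scores $t_\theta,\kappa_\theta,\zeta_\theta$, $\theta\in\Theta$. In row $i$ they are evaluated at $(f_{i,k},R_{i,k})$. For a polynomial $\Phi$ in the variables of items $1,\dots,j$, let $\Delta_j\Phi$ be its value with the response to item $j$ set to $1$, minus its value with that response set to $0$.

A \emph{test for item $j$} is a triple $a=(s,v,\phi)$, where $s\in[N]$, $v$ is a scale, and $\phi$ is a monomial of degree at most $D$ in the variables of items $1,\dots,j$. Its value in row $i$ is
\[
a_i(f)=\frac{g^{s,v}_{i,j}\,\Delta_j\phi}{2m^D}\in[-1,1],
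\]
viewed as a function of the forecast $f=f_{i,j}$ that is about to be chosen. This function is continuous and is known before $R_{i,j}$ is read. Each item has at most $N^2(4mJ)^D\le N^3$ tests.

\subsection{The Sequential Estimator}

Algorithm~\ref{alg} keeps the residuals $R_{i,j}-f_{i,j}$ nearly orthogonal to every test. Its root-finding step is defensive forecasting \citep{VTS05}, combined with an exponential potential as in online multicalibration \citep{GJNPR22}.

\begin{algorithm}[h]
\caption{Sequential estimation by localized moment tests}\label{alg}
\begin{algorithmic}[1]
\STATE Set $\gamma=N^{-1/2}$, and set $S_a=0$ for every test $a$ of every item.
\FOR{$i=1,\dots,N$ and, within each $i$, $j=1,\dots,J$}
\STATE Let $F(f)=\sum_a\sinh(\gamma S_a)\,a_i(f)\big/\sum_a\cosh(\gamma S_a)$, summing over the tests for item $j$.
\STATE If $F(0)\le0$, take $f_{i,j}=0$. Otherwise, if $F(1)\ge0$, take $f_{i,j}=1$. Otherwise, find $f_{i,j}$ with $|F(f_{i,j})|\le\gamma$ by bisection.
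\STATE Announce $h_{i,j}=(1-1/m)f_{i,j}+1/(2m)$ and read $R_{i,j}$.
\STATE Add $a_i(f_{i,j})(R_{i,j}-f_{i,j})$ to $S_a$, for each test $a$ for item $j$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

The function $F$ is $O(Dm^{3/2})$-Lipschitz, so bisection takes $O(\log N)$ steps. The algorithm therefore uses $N^{O(1)}$ arithmetic operations, with an absolute exponent; we count $\exp$, $\log$ and square root as single operations. Running lines 3--5 on an arbitrary response pattern defines $H_i$ on all of $\{0,1\}^J$. It can be evaluated and sampled within the same bound.

\section{Likelihood Guarantees for Arbitrary Data}\label{sec:theory}

Our main theorem compares Algorithm~\ref{alg} with the marginal MLE.

\begin{theorem}\label{thm:main}
There are absolute constants $C_1$ and $C$ with the following property. Let $J,L\ge1$, $0<\varepsilon\le1/2$ and
\[
N\ge(J/\varepsilon)^{C\log(L/\varepsilon)} .
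\]
Run Algorithm~\ref{alg} with $m=\lceil8J/\varepsilon\rceil$ and $D=\lceil C_1\log(L/\varepsilon)\rceil$. Then for every $\RR\in\{0,1\}^{N\times J}$,
\[
\lseq\ \ge\ \lmar_L-\varepsilon N .
\]
\end{theorem}

The error $\varepsilon$ is per subject, not per item, although a subject's log-likelihood is typically of order $J$. For fixed $L$ and $\varepsilon$, the required sample size and time are polynomial in $J$. The bound also applies to every submodel. With $L=2^K$, for example, it covers all cognitive diagnosis models with $K$ binary attributes, over all Q-matrices at once.

A constant degree gives a cost that is polynomial in both $J$ and $L$, with a loss that still does not depend on $J$.

\begin{theorem}\label{thm:poly}
There is an absolute constant $C_2$ with the following property. Let $d\ge2$ be an integer. Run Algorithm~\ref{alg} with $m=8J$ and $D=4d$, where $N\ge(8J^2)^{160d}$. Then for every $\RR\in\{0,1\}^{N\times J}$ and every $L\le\sqrt N$,
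\[
\lseq\ \ge\ \ljoint_L-C_2\,d\,L^{1/d}N .
\]
\end{theorem}

We give three consequences. The first is an oracle inequality with leading constant one. Let $\mathcal M_L$ be the set of response distributions of $L$-class models.

\begin{corollary}\label{cor:KL}
In the setting of Theorem~\ref{thm:main}, let the rows be independent draws from an arbitrary distribution $P$, and put $\bar H=N^{-1}\sum_iH_i$. With probability at least $1-\exp(-N^{1/3})$,
\[
\KL(P\|\bar H)\le\min_{Q\in\mathcal M_L}\KL(P\|Q)+2\varepsilon .
\]
\end{corollary}

The minimum on the right may be of order $J$. When it is zero, Pinsker's inequality gives total variation error at most $\sqrt\varepsilon$. This is the setting of \citet{CM19}, with exponent $O(\log(L/\varepsilon))$ in place of $O(L^2)$.

The second consequence lets one check a fit obtained by EM, tensor-EM or any other method.

\begin{corollary}\label{cor:cert}
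In the setting of Theorem~\ref{thm:main}, the computable number $U=\lseq+\varepsilon N$ is an upper bound on $\lmar_L$ for every data set. If the rows are independent draws from some $P\in\mathcal M_L$, then with probability at least $1-\alpha$,
\[
U\le\lmar_L+\varepsilon N+\log(1/\alpha).
\]
\end{corollary}

A fitted model whose log-likelihood is close to $U$ is therefore certified to be close to the global optimum in likelihood. The model assumption affects only the tightness of this certificate.

The third consequence concerns clustering. Suppose that the subjects are independent, and that subject $i$ has class $z_i\in[L]$ and response distribution $P_{z_i}$. The distributions $P_1,\dots,P_L$ are arbitrary, with mean vectors $\TT_1,\dots,\TT_L$. We measure local dependence and separation by
\[
T=\frac1N\sum_{i=1}^N\KL(P_{z_i}\|Q_{\TT_{z_i}}),\qquad
\beta_J=\frac1J\min_{l\ne l'}\|\TT_l-\TT_{l'}\|^2 .
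\]
Thus $T=0$ under local independence. As in \citet{ZGX23}, $N_e(\hat{\mathbf z})$ counts the subjects whose true class is not the majority class of their estimated cluster.

\begin{corollary}\label{cor:cluster}
In the setting of Theorem~\ref{thm:poly}, divide the forecast vectors $\mathbf h_i=(h_{i,1},\dots,h_{i,J})$ into $L$ clusters by an $\omega$-approximate $k$-means algorithm. If $\beta_J>0$, the resulting assignment satisfies
\[
\ME\,\frac{N_e(\hat{\mathbf z})}{N}\le8(\omega+1)\,\frac{2T+C_2\,d\,L^{1/d}}{J\beta_J}.
\]
\end{corollary}

A constant $\omega$ is attainable in polynomial time \citep{KMNPSW04}. Taking $d$ of order $\log L$, the error rate is $O\{(T+\log L)/(J\beta_J)\}$, with no condition on class sizes, rank or the form of the dependence. For comparison, the bound of \citet{ZGX23} for the exact joint MLE is of order $1/(\sqrt J\beta_J)$, up to logarithms, when $T=0$ and the mean response rate is constant. Their result needs far fewer subjects. So do those of \citet{LG25} and \citet{LeeG26}, which give exponentially small error under their respective model assumptions.

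We close this section with the origins of the ideas. That calibration against a class of tests can imply optimality for a loss is the theme of multicalibration and omniprediction \citep{HKRR18,GKRSW22}. \citet{FP26} use defensive forecasting to build generative models that pass prescribed tests. Our task is to find a small family of tests that controls every LCM likelihood. Moments of logarithmic order, and the trade-off $d\,L^{1/d}$, appear in Gaussian mixture clustering and list-decodable estimation \citep{DKS18,HL18,KSS18}. Expansions around anchor points are used by \citet{DD26} for well-specified Gaussian mixtures. The control of a long product by its low-order elementary symmetric polynomials is due to \citet{GY14}; see also \citet{T23}. Lemma~\ref{lem:product} below is a variant, for which we give a direct proof. The new ingredients are the gates \eqref{eq:gate} and the polynomial supermartingales that turn the gated tests into a likelihood bound.

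\section{Computational Limits}\label{sec:limits}

\subsection{The Estimator Must Leave the Model}

The distributions $H_i$ are not $L$-class models. Leaving the model is known to help in logistic regression \citep{FKLMS18}. Here it is necessary unless $\mathrm P=\mathrm{NP}$.

\begin{proposition}\label{prop:hard}
For every fixed $c$, it is NP-hard to approximate $\lmar_2$ within additive error $N$, even on matrices with $N\ge J^c$. In particular, it is NP-hard to find a two-class model with log-likelihood at least $\lmar_2-N$.
\end{proposition}

This is consistent with Theorem~\ref{thm:main}, since $\lseq$ can be much larger than $\lmar_2$ when the model fits badly.

\subsection{The Exponent $\log L$}

The following reduction is in the spirit of those of \citet{FOS08} and \citet{CM19}. For a set $S$ of $k$ items, let
\[
P_S(x)=2^{-J}\Big(1+\tfrac12(-1)^{\sum_{j\in S}x_j}\Big).
\]
Conditioning on the items in $S$ shows that $P_S\in\mathcal M_L$ with $L=2^k$. Its KL divergence from the uniform distribution exceeds $0.13$.

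Take any sequential estimator with $\lseq\ge\lmar_L-N/20$, and consider the event $\lseq+NJ\log2>N/20$. Under $P_S$ its probability is $1-e^{-\Omega(N)}$, by Hoeffding's inequality. Under the uniform distribution its probability is at most $e^{-N/20}$, because $\prod_i2^JH_i(\RR_i)$ has mean one. So sample size and time $J^{o(\log L)}$ would suffice to detect a noisy $k$-sparse parity in time $J^{o(k)}$. The best known algorithms take time $J^{\Theta(k)}$ \citep{V15}, and statistical query algorithms cannot do better \citep{BFJKMR94}. Subject to the hardness of that problem, the exponent in Theorem~\ref{thm:main} has the optimal order in $L$, even for well-specified data.

\section{Discussion}\label{sec:disc}

The global maximum likelihood of a latent class model can be matched on arbitrary data, with an exponent of the same order in $L$ as well-specified data appear to require. This is a result about computational complexity. The constants in our exponents are very large and we have not tried to reduce them, so Algorithm~\ref{alg} is not a practical replacement for EM. It would be useful to know whether a small, adaptively chosen set of tests retains a guarantee of this type. Responses missing by design are another open problem, because the gates use the fact that each earlier subject received a forecast on every item.

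\section*{Appendix 1: Proof of Theorem \ref{thm:main}}

\textbf{Outline of proof idea.} The argument is deterministic and has seven steps. Steps 1--4 hold for any $m$ and $D$ satisfying \eqref{eq:N}, and are reused for Theorem~\ref{thm:poly}.

\textbf{Step 1}: Show that every test sum $S_a$ is small.

\textbf{Step 2}: Deduce an optional stopping inequality for low-degree polynomials, with the average over rows in place of an expectation.

\textbf{Step 3}: For a fixed class and scale, find a gate that localizes the rows whose forecasts are near that class.

\textbf{Step 4}: Bound the upper tail of the log-likelihood ratio at all scales.

\textbf{Step 5}: Prove an inequality for truncating a long product.

\textbf{Step 6}: At the smallest scale, show that the likelihood ratio has average at most about one after a few rows are discarded.

\textbf{Step 7}: Combine the classes by Jensen's inequality.

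\bigskip\noindent\textbf{Step 1.}

\begin{lemma}\label{lem:calib}
When Algorithm~\ref{alg} ends, $|S_a|\le4\sqrt N\log N$ for every test $a$.
\end{lemma}

\begin{proof}
Fix $j$ and consider the potential $\sum_a\cosh(\gamma S_a)$ over the tests for item $j$. Since $e^z\le1+z+z^2$ for $|z|\le1$, we have, for $|y|\le1$,
\[
\cosh(\gamma S+\gamma y)\le(1+\gamma^2)\cosh(\gamma S)+\gamma y\sinh(\gamma S).
\]
Each case in line 4 ensures $F(f_{i,j})(x-f_{i,j})\le\gamma$ for both $x=0$ and $x=1$. So each row multiplies the potential by at most $1+2\gamma^2$. The potential starts at no more than $N^3$ and ends at no more than $e^2N^3$. Hence $\gamma|S_a|\le\log(2e^2N^3)\le4\log N$.
\end{proof}

\noindent\textbf{Step 2.} For a formal polynomial $\Phi$ in the variables, let $\|\Phi\|_1$ be the sum of the absolute values of its coefficients. This norm is submultiplicative. If $\Phi$ involves only items $1,\dots,j$, let $\ME_j\Phi$ be its value in row $i$ after the response to item $j$ is averaged over $\mathrm{Bernoulli}(f_{i,j})$. This is an algebraic operation and presumes nothing about the data. We have
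\begin{equation}\label{eq:resid}
\Phi-\ME_j\Phi=(R_{i,j}-f_{i,j})\,\Delta_j\Phi .
\end{equation}

\begin{lemma}\label{lem:stop}
Fix $s$ and a scale $v$. For $i>s$, let $\tau_i$ be the last item $j$ with $g^{s,v}_{i,j}=1$. Let $\Phi_0\ge0$ be a constant. For $j\in[J]$, let $\Phi_j$ be a polynomial in the variables of items $1,\dots,j$, with degree at most $D$ and $\|\Phi_j\|_1\le3(2J)^D$. Suppose that $\ME_j\Phi_j\le\Phi_{j-1}$ in every row $i>s$ and for every $j\le\tau_i$. Then, with each term evaluated in its own row,
\[
\frac1N\sum_{i>s}\Phi_{\tau_i}\le\Phi_0+N^{-1/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:resid}, in row $i$,
\[
\Phi_{\tau_i}-\Phi_0=\sum_jg^{s,v}_{i,j}(\Phi_j-\Phi_{j-1})\le\sum_jg^{s,v}_{i,j}(R_{i,j}-f_{i,j})\,\Delta_j\Phi_j .
\]
Sum over $i$ and expand each $\Phi_j$ into monomials. A monomial contributes its coefficient times $2m^DS_a$ for some test $a$. By Lemma~\ref{lem:calib}, the total divided by $N$ is at most $24J(2mJ)^DN^{-1/2}\log N$. By \eqref{eq:N}, we have $24J(2mJ)^D\le(mJ)^{4D}\le N^{1/10}$ and $\log N\le N^{3/20}$.
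\end{proof}

\noindent\textbf{Step 3.} From here through Step 6, fix $\TT\in\Theta^J$. It may depend on the whole data set. In a given row write $t_j,\kappa_j,\zeta_j$ for the scores \eqref{eq:scores} of item $j$ at $\theta_j$, and put
\[
V_j=\sum_{k\le j}\kappa_k,\qquad M_j=\sum_{k\le j}\zeta_k,\qquad
\Pi=\prod_{j=1}^J(1+t_j)^2=(1-1/m)^J\,\frac{Q_{\TT}(\RR_i)}{H_i(\RR_i)} .
\]
We suppress the row index. Note that $\Pi\le(2m)^J$. Let $\psi(y)=e^y-1-y$.

\begin{lemma}\label{lem:local}
For all $\theta\in\Theta$ and $f\in[0,1]$, the scores satisfy:
\begin{itemize}
\item[(a)] $\kappa=\frac12\|u(f)-(\sqrt{\theta(0)},\sqrt{\theta(1)},0)\|^2\in[0,1]$;
\item[(b)] $\ME_ft=-\kappa$ and $\ME_ft^2\le2\kappa$;
\item[(c)] $\ME_f\zeta=0$ and $\log(1+t)\le\zeta-\kappa$;
\item[(d)] $\ME_f\psi(\lambda|\zeta|)\le8\lambda^2\kappa$ for $0\le\lambda\le1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
The two vectors in (a) are nonnegative unit vectors with inner product $\ME_f(1+t)=1-\kappa$. Part (b) follows from $\ME_f(1+t)^2\le\theta(0)+\theta(1)=1$. For (c), note that $\log(1+t)\le\xi\le t$, so $\ME_f\xi\le-\kappa$.

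For (d), first observe that $\psi(|\xi|)\le t^2$. Indeed, for $t\ge0$ the left side is $t-\log(1+t)\le t^2/2$, and for $-1\le t<0$ it is at most $(e-2)t^2$. The function $\psi$ is convex and increasing on $[0,\infty)$, and $\psi(cy)\le c^2\psi(y)$ there for $c\in[0,1]$. With Jensen's inequality this gives
\[
\ME_f\psi(\lambda|\zeta|)\le\tfrac12\ME_f\psi(2\lambda|\xi|)+\tfrac12\psi(2\lambda\ME_f|\xi|)\le4\lambda^2\,\ME_f\psi(|\xi|)\le8\lambda^2\kappa .\qedhere
\]
\end{proof}

Part (c) gives, in every row,
\begin{equation}\label{eq:logPi}
\log\Pi\le2(M_J-V_J).
\end{equation}

For a scale $v$, let $s(v)$ be the first row with $V_J\le v$, and let $I_v$ be the set of all later rows with $V_J\le v$. If no row has $V_J\le v$, then $I_v$ is empty and the bounds below for this scale are trivial. Otherwise, use the gate with $s=s(v)$. It has two properties:
\begin{equation}\label{eq:gateprop}
V_j\le10v\quad\text{for all }i>s(v),\ j\le\tau_i;\qquad\qquad\tau_i=J\quad\text{for all }i\in I_v .
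\end{equation}
Both follow from Lemma~\ref{lem:local}(a) and the Euclidean triangle inequality. If the gate is open at item $j$, then $\sqrt{V_{j-1}}\le\sqrt{4v}+\sqrt v$, so $V_j\le9v+1\le10v$. If $i\in I_v$, then $\sum_k\rho(f_{i,k},f_{s,k})\le(\sqrt v+\sqrt v)^2=4v$.

We will discount by powers of $1-V_j/(20v)$. By \eqref{eq:gateprop}, whenever the gate is open at item $j$,
\begin{equation}\label{eq:discount}
\frac12\le1-\frac{V_j}{20v}\le e^{-\kappa_j/(20v)}\Big(1-\frac{V_{j-1}}{20v}\Big).
\end{equation}
The quantity $V_j$ does not depend on the response to item $j$.

\bigskip\noindent\textbf{Step 4.} Put $C_0=2^{15}$, and let $d\ge2$ be an integer with $4d\le D$.

\begin{lemma}\label{lem:tail}
For every scale $v\ge d$,
\[
\frac1N\sum_{i\in I_v}2(M_J-v/4)_+\le v\,(C_0d/v)^d .
\]
\end{lemma}

\begin{proof}
Let $\sigma^2=320dv$, $\varphi(y)=(1+y^2/\sigma^2)^d$ and $\lambda=2d/\sigma$. Then $\lambda\le1/2$ and $8\lambda^2=d/(10v)$. The roots $w_1,\dots,w_{2d}$ of $\varphi$ are at distance $\sigma$ from the real line, and for real $y$,
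\[
\varphi(y+\zeta)=\varphi(y)\prod_{k=1}^{2d}\Big(1+\frac{\zeta}{y-w_k}\Big).
\]
So the coefficient of $\zeta^n$ is at most $\varphi(y)\lambda^n/n!$ in absolute value. The linear term has mean zero, and Lemma~\ref{lem:local}(d) yields
\[
\ME_j\varphi(M_j)\le\varphi(M_{j-1})\{1+\ME_j\psi(\lambda|\zeta_j|)\}\le\varphi(M_{j-1})\,e^{d\kappa_j/(10v)} .
\]
By \eqref{eq:discount}, the polynomials $\Phi_j=\varphi(M_j)\{1-V_j/(20v)\}^{2d}$ satisfy $\ME_j\Phi_j\le\Phi_{j-1}$ while the gate is open. They are nonnegative, have degree at most $4d$ and norm at most $(2J)^{4d}$, and $\Phi_0=1$. On $I_v$ we have $\Phi_{\tau_i}\ge4^{-d}(M_J/\sigma)^{2d}$. Lemma~\ref{lem:stop} therefore gives
\[
\frac1N\sum_{i\in I_v}M_J^{2d}\le2(1280dv)^d .
\]
To finish, use $(y-v/4)_+\le y^{2d}(v/4)^{1-2d}$ and $16\cdot1280\le C_0$.
\end{proof}

Fix a base scale $v_0\ge2d$, and call the rows $s(v)$, $v\ge v_0$, \emph{anchors}. For any other row, let $v$ be the smallest scale with $v\ge v_0$ and $V_J\le v$. It exists because $V_J\le J\le N/2$, and the row belongs to $I_v$. Define
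\[
X_i=\begin{cases}J\log(2m)+d&\text{if row $i$ is an anchor},\\ 2(M_J-v/4)_+&\text{otherwise}.\end{cases}
\]
We claim that
\begin{equation}\label{eq:X}
\log\Pi\le X_i+v_0/2\quad\text{for all }i,\qquad\qquad
\log\Pi\le X_i-d\quad\text{for }i\notin I_{v_0}.
\end{equation}
For anchors this follows from $\Pi\le(2m)^J$. For other rows with $v=v_0$, it follows from \eqref{eq:logPi}. If $v\ge2v_0$, then $V_J>v/2$, and \eqref{eq:logPi} gives $\log\Pi\le2M_J-v\le X_i-v/2$.

There are at most $1+\log_2N$ anchors. By \eqref{eq:N} they contribute at most $N^{-1/2}$ to the average of the $X_i$. The bounds of Lemma~\ref{lem:tail} at least halve from one scale to the next, since $d\ge2$. Hence
\begin{equation}\label{eq:avgX}
\frac1N\sum_{i=1}^NX_i\le2v_0(C_0d/v_0)^d+N^{-1/2}.
\end{equation}

\bigskip\noindent\textbf{Step 5.} Step 4 loses $v_0/2$ on the rows of $I_{v_0}$. To remove this loss we approximate $\sqrt\Pi$ itself by a polynomial.

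\begin{lemma}\label{lem:product}
Let $e_k$ be the elementary symmetric polynomials of real numbers $y_1,\dots,y_J$, with $e_0=1$ and $e_k=0$ for $k>J$. Put $G=\sum_{k=0}^K4^ke_k^2$. If $2^{8-K}G^4\le1/2$, then
\[
\Big|\prod_{j=1}^J(1+y_j)-\sum_{k=0}^Ke_k\Big|\le2^{8-K}G^4 .
\]
\end{lemma}

\begin{proof}
Let $Y(z)=\prod_j(1+zy_j)=\sum_ke_kz^k$ and $\mu(r)=\max_{|z|=r}|Y(z)|\ge1$. We first show that
\begin{equation}\label{eq:double}
\mu(2r)\le\mu(r)^8 .
\end{equation}
For real $w$, the inequality $\log y\ge1-1/y$ gives
\[
\frac{w^2}{1+w^2}\le\log(1+w^2),\qquad
\frac{w}{1+w^2}\le\frac{w+w^2}{1+w+w^2}\le\log(1+w+w^2).
\]
The comparison of the two fractions reduces to $w^4\ge0$. So for $c\in[0,1]$,
\[
1+4cw+4w^2\le(1+w^2)\exp\Big(\frac{4cw+3w^2}{1+w^2}\Big)\le(1+w^2)^4(1+w+w^2)^{4c}.
\]
Let $|z|=2r$ and $\operatorname{Re}z=2rc\ge0$. Put $w=ry_j$ and multiply over $j$ to obtain
\[
|Y(z)|\le|Y(\mathrm ir)|^4\,|Y(re^{\mathrm i\pi/3})|^{4c}\le\mu(r)^8 .
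\]
If $\operatorname{Re}z<0$, replace $z$ by $-z$ and each $y_j$ by $-y_j$, which leaves $\mu$ unchanged. This proves \eqref{eq:double}.

Now let $r\le1$. The Cauchy--Schwarz inequality and Cauchy's coefficient estimate give
\[
\sum_{k\le K}|e_k|r^k\le\sqrt{4G/3},\qquad
\sum_{k>K}|e_k|r^k\le2^{-K}\mu(2r)\le2^{-K}\mu(r)^8 .
\]
If $\mu(r)=2\sqrt G$ for some $r\le1$, these bounds give $2\sqrt G\le\sqrt{4G/3}+1/2$. This is impossible because $G\ge1$. Since $\mu$ is continuous and $\mu(0)=1$, we conclude that $\mu(1)<2\sqrt G$. The second bound at $r=1$ proves the lemma.
\end{proof}

\noindent\textbf{Step 6.} Let $v_0$ be the power of two in $[4C_0d,8C_0d)$, and put
\[
\delta=2^{-d},\qquad n=260v_0,\qquad K=4n+9d+12 .
\]
Assume $D\ge2K+n$; this lower bound is $O(d)$. By \eqref{eq:N}, $v_0$ is a scale and $N^{-1/4}\le\delta$.

\begin{lemma}\label{lem:near}
There is a set $I'\subseteq I_{v_0}$ with $|I_{v_0}\setminus I'|\le4^{-d}N$ and $N^{-1}\sum_{i\in I'}\Pi\le1+6\delta$.
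\end{lemma}

\begin{proof}
Let $e_{k,j}$ be the $k$th elementary symmetric polynomial of $t_1,\dots,t_j$. Define
\[
A_j=\sum_{k=0}^Ke_{k,j},\qquad G_j=\sum_{k=0}^K4^ke_{k,j}^2,\qquad W_j=G_j\Big(1-\frac{V_j}{20v_0}\Big)^n .
\]
Suppose the gate for the scale $v_0$ is open at item $j$, and abbreviate $e_k=e_{k,j-1}$. For $k\ge1$ we have $e_{k,j}=e_k+t_je_{k-1}$. Lemma~\ref{lem:local}(b) gives
\[
\ME_je_{k,j}^2\le e_k^2+2\kappa_j|e_ke_{k-1}|+2\kappa_je_{k-1}^2 .
\]
Moreover, $\sum_{k=1}^K4^k|e_ke_{k-1}|\le2G_{j-1}$ and $\sum_{k=1}^K4^ke_{k-1}^2\le4G_{j-1}$. Hence $\ME_jG_j\le(1+12\kappa_j)G_{j-1}$. Since $n/(20v_0)=13$ and $\kappa_j\le1$, \eqref{eq:discount} gives
\begin{equation}\label{eq:W}
\ME_jW_j\le e^{-\kappa_j}W_{j-1}\le(1-\kappa_j/2)W_{j-1}.
\end{equation}

Next, $A_j=A_{j-1}+t_jB$, where $B=A_{j-1}-e_K$. We have
\[
|B|\le\sqrt{4G_{j-1}/3},\qquad|e_K|\le2^{-K}\sqrt{G_{j-1}},\qquad G_{j-1}\le2^nW_{j-1}.
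\]
Using Lemma~\ref{lem:local}(b) again,
\begin{equation}\label{eq:A}
\ME_jA_j^2\le A_{j-1}^2-2\kappa_jA_{j-1}B+2\kappa_jB^2=A_{j-1}^2-2\kappa_jBe_K\le A_{j-1}^2+3\cdot2^{n-K}\kappa_jW_{j-1}.
\end{equation}
By \eqref{eq:W} and \eqref{eq:A}, both $W_j$ and $A_j^2+6\cdot2^{n-K}W_j$ satisfy the supermartingale condition of Lemma~\ref{lem:stop}. Both are nonnegative and have degree at most $2K+n\le D$. The norm condition holds because $\|A_j^2\|_1\le(2J)^{2K}$, $\|W_j\|_1\le2(2J)^{2K+n}$ and $6\cdot2^{n-K}\le\delta$. Since $A_0=W_0=1$, Lemma~\ref{lem:stop} and \eqref{eq:gateprop} give
\begin{equation}\label{eq:AG}
\frac1N\sum_{i\in I_{v_0}}G_J\le2^{n+1},\qquad\frac1N\sum_{i\in I_{v_0}}A_J^2\le1+2\delta .
\end{equation}

Let $I'$ consist of the rows of $I_{v_0}$ with $G_J\le2^{n+1+2d}$. By \eqref{eq:AG}, at most $4^{-d}N$ rows of $I_{v_0}$ are excluded. On $I'$ we have $2^{8-K}G_J^4\le\delta$ by the choice of $K$. Lemma~\ref{lem:product} then gives $\sqrt\Pi\le|A_J|+\delta$, and so $\Pi\le(1+\delta)A_J^2+2\delta$. By \eqref{eq:AG},
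\[
\frac1N\sum_{i\in I'}\Pi\le(1+\delta)(1+2\delta)+2\delta\le1+6\delta .\qedhere
\]
\end{proof}

We summarize Steps 4 and 6 as a factorization. Put
\[
\Psi_i=\delta+\Pi\,\mathbb I\{i\in I'\},\qquad E_i=X_i+v_0\,\mathbb I\{i\in I_{v_0}\setminus I'\}\ge0 .
\]
Then $\Pi\le\Psi_ie^{E_i}$ in every row. This is clear on $I'$. Elsewhere it follows from \eqref{eq:X}, because $\log(1/\delta)\le d\le v_0/2$. By \eqref{eq:avgX} and Lemma~\ref{lem:near}, the average of the $E_i$ is at most $3v_04^{-d}+\delta$. Since $v_0\le8C_0d$ and $d\le2^d$, we obtain
\begin{equation}\label{eq:factor}
\Pi\le\Psi_ie^{E_i},\qquad\frac1N\sum_i\Psi_i\le1+7\delta,\qquad\frac1N\sum_iE_i\le(24C_0+1)\delta .
\end{equation}

\bigskip\noindent\textbf{Step 7.} Take $d=\lceil\log_2(L/\varepsilon)\rceil+21$. Since $L/\varepsilon\ge2$, an absolute $C_1$ ensures $D\ge2K+n$. Since $mJ\le9J^2/\varepsilon$ and $J/\varepsilon\ge2$, an absolute $C$ then ensures \eqref{eq:N}.

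Let $(\mathbf p,\TT_1,\dots,\TT_L)$ be a marginal MLE. Round each item parameter $\theta$ to $\theta'=\lceil(m-1)\theta\rceil/m\in\Theta$. Then $\theta'(x)\ge(1-1/m)\theta(x)$ for both $x$. Let $\Pi_{l,i}$, $\Psi_{l,i}$ and $E_{l,i}$ be the quantities above for the rounded class $l$ and row $i$. We have
\begin{equation}\label{eq:round}
\frac{Q_{\TT_l}(\RR_i)}{H_i(\RR_i)}\le(1-1/m)^{-2J}\,\Pi_{l,i}\le e^{4J/m}\,\Pi_{l,i}.
\end{equation}
As the $E_{l,i}$ are nonnegative,
\[
\log\sum_lp_l\Pi_{l,i}\le\log\sum_lp_l\Psi_{l,i}+\sum_lE_{l,i}.
\]
Average over $i$, apply Jensen's inequality to the first term on the right, and use \eqref{eq:factor}:
\[
\frac{\lmar_L-\lseq}{N}\le\frac{4J}m+\log(1+7\delta)+L(24C_0+1)\delta\le\frac\varepsilon2+25C_0L\,2^{-d}\le\varepsilon .
\]
This proves Theorem~\ref{thm:main}.\qed

\section*{Appendix 2: Proof of Theorem \ref{thm:poly}}

Condition \eqref{eq:N} holds by assumption. Round the item parameters of a joint MLE as in Step 7. Let $v_0$ be the smallest power of two that is at least $C_0dL^{1/d}$. It is a scale, because $L\le\sqrt N$ and $2C_0d\le\sqrt N$. Apply Step 4 to each class $l$, and write $X_{l,i}$ for the resulting quantities. By \eqref{eq:X},
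\[
\max_l\log\Pi_{l,i}\le v_0/2+\sum_lX_{l,i}.
\]
By \eqref{eq:avgX}, each $X_{l,i}$ has average at most $2v_0/L+N^{-1/2}$ over the rows. With \eqref{eq:round} and $m=8J$,
\[
\frac{\ljoint_L-\lseq}N\le\frac12+\frac{v_0}2+2v_0+1\le6C_0\,d\,L^{1/d}.
\]
So we may take $C_2=6C_0$.\qed

\section*{Appendix 3: Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{cor:KL}]
Let $Q\in\mathcal M_L$ attain the minimum. Obtain $Q'\in\mathcal M_L$ by replacing each item parameter $\theta$ with $(1-1/m)\theta+1/(2m)$. Then $Q'\ge(1-1/m)^JQ$, so $\KL(P\|Q')\le\KL(P\|Q)+\varepsilon/4$.

Put $Y_i=\log\{Q'(\RR_i)/H_i(\RR_i)\}$. Theorem~\ref{thm:main} gives $\sum_iY_i\le\varepsilon N$. Also $|Y_i|\le J\log(2m)\le N^{1/40}$, and the conditional mean of $Y_i$ given the earlier rows is $\KL(P\|H_i)-\KL(P\|Q')$. By the Azuma--Hoeffding inequality, with probability at least $1-\exp(-N^{9/20}/2)\ge1-\exp(-N^{1/3})$,
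\[
\frac1N\sum_i\KL(P\|H_i)\le\KL(P\|Q')+\varepsilon+N^{-1/4}.
\]
By convexity the left side is at least $\KL(P\|\bar H)$. Finally, $N^{-1/4}\le1/m\le\varepsilon/8$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cert}]
The first statement is Theorem~\ref{thm:main}. For the second, $\prod_iH_i(\RR_i)/P(\RR_i)$ has mean at most one. By Markov's inequality, with probability at least $1-\alpha$,
\[
\lseq\le\sum_i\log P(\RR_i)+\log(1/\alpha)\le\lmar_L+\log(1/\alpha).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cluster}]
Put $b=C_2dL^{1/d}$. Theorem~\ref{thm:poly} gives $\sum_i\log\{Q_{\TT_{z_i}}(\RR_i)/H_i(\RR_i)\}\le Nb$. Taking expectations yields $\sum_i\ME\,\KL(P_{z_i}\|H_i)\le N(T+b)$.

Let $\boldsymbol\pi_i$ be the vector whose $j$th entry is the true conditional probability of $R_{i,j}=1$, given the earlier responses of subject $i$. The chain rule and Pinsker's inequality give
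\[
2\ME\|\boldsymbol\pi_i-\mathbf h_i\|^2\le\ME\,\KL(P_{z_i}\|H_i),\qquad
2\ME\|\boldsymbol\pi_i-\TT_{z_i}\|^2\le\KL(P_{z_i}\|Q_{\TT_{z_i}}).
\]
So $\Gamma=\sum_i\|\mathbf h_i-\TT_{z_i}\|^2$ has mean at most $N(2T+b)$.

Let $\mathbf c_i$ be the center assigned to subject $i$. The optimal $k$-means cost is at most $\Gamma$, so $\sum_i\|\mathbf c_i-\TT_{z_i}\|^2\le2(\omega+1)\Gamma$. Within a cluster, all subjects with $\|\mathbf c_i-\TT_{z_i}\|^2<J\beta_J/4$ share one true class, by the triangle inequality. Hence $N_e(\hat{\mathbf z})$ is at most the number of remaining subjects, which is at most $8(\omega+1)\Gamma/(J\beta_J)$.
\end{proof}

\section*{Appendix 4: Proof of Proposition \ref{prop:hard}}

We reduce from minimum bisection, which is NP-hard \citep{GJS76}: given a graph on $2n$ vertices, find the least number of edges between two parts of size $n$. We may assume that $n$ is large. Form a matrix with one row for each vertex. Its columns are the incidence vector of each edge and $b=20n^4$ copies of the indicator vector of each vertex.

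Fix a partition of the rows into classes of sizes $n_1\le n_2$, and optimize the item parameters. A column with $k$ ones in a class of size $y$ adds
\[
\chi(y,k)=k\log\frac yk+(y-k)\log\frac y{y-k}
\]
to the negative joint log-likelihood, with $0\log(y/0)=0$. The edge columns contribute between $0$ and $4n^3$ in total. The vertex columns contribute $b\{\nu(n_1)+\nu(n_2)\}$, where $\nu(0)=\nu(1)=0$ and, for $y\ge2$,
\[
\nu(y)=y\,\chi(y,1)=y\log y+y-\sum_{k\ge1}\frac{y^{1-k}}{k(k+1)},\qquad
\nu''(y)\ge\frac1y-\frac1{y^2(y-1)}\ge\frac1{2y}.
\]
Thus $\nu(n_1)+\nu(n_2)-2\nu(n)\ge1/(4n)$ when $2\le n_1<n$. When $n_1\le1$, the difference is $2n\log2-O(\log n)$, which is larger still. Since $b/(4n)>4n^3$, every optimal partition is a bisection.

For a bisection, a cut edge costs $2\chi(n,1)$ and an uncut edge costs $\chi(n,2)$. Their difference tends to $2\log2$, so it exceeds one for large $n$. Hence $-\ljoint_2$ is a known affine function of the minimum bisection, with slope greater than one.

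Finally, repeat every column $8n$ times and every row $r$ times, where $r$ is polynomial in $n$ and large enough that $N=2nr\ge J^c$. This multiplies $\ljoint_2$ by $8nr$, so the slope now exceeds $4N$. By \eqref{eq:sandwich}, an approximation of $\lmar_2$ within $N$ confines $\ljoint_2$ to an interval of length less than $3N$. It therefore determines the minimum bisection.\qed

\end{document}
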